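\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\S{\mathbf{S}}
\def\W{\mathcal{W}}
\def\Ma{\mathcal{M}}
\def\cyc#1{\langle #1\rangle}
\def\qed{\hbox{\ Q.E.D.}\vspace{.3cm}}

\title{Closed minimal geodesics and global solutions\\ of the Hamilton-Jacobi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a C$^\infty$ closing lemma for minimal geodesics, valid in every
dimension. If the fundamental group of a closed manifold has a non-elementary
hyperbolic quotient, then an open and dense set of metrics in each conformal
class have a hyperbolic closed geodesic which is globally minimizing in the
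corresponding covering. It is the only minimizing geodesic with its ends, and
these ends can be placed in any given open set. For such metrics the
Hamilton-Jacobi equation on the covering has a single global solution for almost
every point at infinity.
\end{abstract}

\section{Introduction}

Consider a closed connected Riemannian manifold $(M,g)$ and a regular covering
$\pi:X\to M$ with group $\Gamma$. We assume that $\Gamma$ is a non-elementary
Gromov hyperbolic group with no non-trivial finite normal subgroup. The last
condition is harmless, since one can divide by the largest such subgroup. We
write $\partial X$ for the Gromov boundary, and $\gamma^-,\gamma^+\in\partial X$
for the repelling and attracting points of an element $\gamma$ of infinite order.

The global solutions on $X$ of the Hamilton-Jacobi equation
$$\Vert d_xu\Vert=1$$
are built from minimizing geodesics (\cite{F}, \cite{FM}). A $1$-Lipschitz
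function $u$ is a {\sl weak KAM solution coming from} $\xi\in\partial X$ if every
point is the end of a ray $\alpha:(-\infty,0]\to X$ with $\alpha(-\infty)=\xi$,
along which $u$ increases at unit rate. A {\sl line} is a geodesic
$\R\to X$ that minimizes length between any two of its points. Any two distinct
points of $\partial X$ are joined by a line.

On a closed manifold, Maderna \cite{Md} showed that weak KAM solutions inherit
every connected group of symmetries, by reading them on Mather's set and
following the calibrated curves. He also pointed out that Busemann functions
obey no such rule. On $X$ the basic questions are therefore how many solutions
come from a given point at infinity, and what the Mather sets carrying them are.

For orientable surfaces the answers are known. Morse \cite{Mo} proved that the
fixed points of every non-trivial deck transformation are joined by a line
covering a closed geodesic. Schr\"oder \cite{S} proved that solutions are unique
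in almost every direction. He observed that in higher dimension, on manifolds
that admit a metric of negative curvature, the same would follow from the
existence of one pair of ends joined by a single line. Both authors rely on the
fact that curves separate the plane. In higher dimension it can happen that no
line at all covers a closed geodesic (see section \ref{examples}).

Ma\~n\'e \cite{Ma} asked whether the minimizing measures of a generic Lagrangian
are periodic, in a given cohomology class or in an open and dense set of
classes. Massart \cite{Ms} answered the second question on orientable surfaces.
The closing results for minimizers known to us need a low dimension, a topology
of low regularity, or a hyperbolicity assumption on the flow (see \cite{FR},
\cite{C}). Our main result settles the homotopical form of the second question
for Riemannian metrics, with none of these restrictions.

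\begin{theorem}\label{main}
Let $O$ be a non-empty open set of pairs of distinct points of $\partial X$. In
every conformal class on $M$, the metrics with the following property form a set
which is open in the {\rm C}$^2$ topology and dense in the {\rm C}$^\infty$
topology. There is $\zeta\in\Gamma$ of infinite order, with
$(\zeta^-,\zeta^+)\in O$, such that exactly one line goes from $\zeta^-$ to
$\zeta^+$, and this line covers a hyperbolic closed geodesic.
\end{theorem}

A line of $X$ lifts to a line of the universal covering. So the theorem produces
closed minimal geodesics, in the sense of Morse, whenever $\pi_1(M)$ has a
non-elementary hyperbolic quotient. It says nothing about a class $\zeta$ fixed
in advance.

Recall that $\xi\in\partial X$ is a {\sl Myrberg point} if, for $o\in X$, the
$\Gamma$-orbit of $(\xi,o)$ accumulates on every pair of distinct boundary
points. These points have full Patterson-Sullivan measure (see \cite{Y}).

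\begin{corollary}\label{cor}
In every conformal class:

a) For a {\rm C}$^\infty$ generic metric, the pairs of ends of lines covering
hyperbolic closed geodesics are dense, and a residual set of pairs are joined by
a single line.

b) For an open and dense set of metrics, exactly one weak KAM solution, up to a
constant, comes from each Myrberg point.
\end{corollary}

The difficulty is that a shortest closed geodesic need not remain shortest when
it is run several times. A well dug along it would cure this if it were strong
enough, but a C$^\infty$-small well is weak. We make the geodesic pass through
$N$ places where the length is already convex, with a constant independent of
$N$. It is then enough to recentre these $N$ wells, which is an arbitrarily small
perturbation.

Several ingredients are borrowed. Perturbing by a function that vanishes on a
minimizing set is Ma\~n\'e's device \cite{Ma}. The exchange of nearby curves is
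Mather's \cite{M}. Hyperbolicity is obtained as in Contreras and Iturriaga
\cite{CI}. The word used in section \ref{reduction} is modelled on Merlet's
construction of max-plus products of rank one \cite{Me}. Part b) of the corollary
follows from the theorem along the lines of Schr\"oder's remark.


\section{Lines and Mather's sets of an axis.}\label{prelim}

Fix $o\in X$ and let $d$ be the distance. Curves are parametrized by arc length,
and they converge uniformly on compact intervals, after a shift of the parameter.
A sequence of curves is {\sl almost minimizing} if their lengths exceed the
distances between their ends by $o(1)$.

We use the following standard facts (see \cite{BH}). Their constants are uniform
while the conformal factor stays between two positive numbers. A quasi-geodesic
stays at bounded distance from the minimizing curves with the same ends. A curve
which is minimizing on a large enough scale is a quasi-geodesic. So is a sequence
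of points with bounded consecutive Gromov products and large enough steps. An
almost minimizing sequence meeting a compact set has a subsequence that
converges, together with its ends, to a minimizing curve; here the metrics may
also vary and converge uniformly. Finally, minimizing curves have no corners, so
two lines with different images meet at most once.

Call $\gamma\in\Gamma$ {\sl simple} if it has infinite order and the stabilizer
of $\{\gamma^-,\gamma^+\}$ is $\cyc\gamma$. Such elements exist because $\Gamma$
has no non-trivial finite normal subgroup (\cite{DGO}, Lemma 6.18). Fix one, and
call every $\beta\notin\cyc\gamma$ a {\sl turn}. The turns fall into infinitely
many double cosets of $\cyc\gamma$, because the distance from $\cyc\gamma o$ to
$\beta\cyc\gamma o$ is unbounded.

In a hyperbolic group, an element fixing one of $\gamma^\pm$ fixes both. Hence
the stabilizer of either point is $\cyc\gamma$. No $h$ sends $\gamma^-$ to
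$\gamma^+$, since $h\gamma h^{-1}$ would lie in $\cyc\gamma$, and then so would
$h$. For turns $\beta,\beta'$ and $h\in\Gamma$ this gives the rule
\begin{equation}\label{ends}
\begin{array}{l}
\{\gamma^-,\beta\gamma^+\}\neq\{h\gamma^-,h\gamma^+\}\,;\\
\{\gamma^-,\beta\gamma^+\}=\{h\gamma^-,h\beta'\gamma^+\}\ \Rightarrow\
h\in\cyc\gamma,\ \ \beta\in\cyc\gamma\beta'\cyc\gamma,\ \hbox{ and }
h=1\hbox{ if }\beta=\beta'.
\end{array}
\end{equation}

The sequence $d(x,\gamma^kx)$ is subadditive, and superadditive up to a constant.
So there is $\ell>0$ such that, for $x$ in a compact set,
\begin{equation}\label{stable}
|k|\ell\leq d(x,\gamma^kx)\leq|k|\ell+C\,.
\end{equation}
A {\sl $\gamma$-function} is a $1$-Lipschitz function $u$ with
$u\circ\gamma=u+\ell$. Examples are
$$u_x(y)=\inf_{k\in\Z}\,\{d(\gamma^kx,y)+k\ell\}\,,\qquad
v_x(y)=\sup_{k\in\Z}\,\{k\ell-d(y,\gamma^kx)\}\,.$$
A curve is {\sl calibrated} by $u$ if $u$ increases along it at unit rate. If two
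curves are calibrated by the same function and one ends where the other starts,
they join without a corner.

The velocities of the lines from $\gamma^-$ to $\gamma^+$ form a compact
flow-invariant subset $\Lambda$ of the unit tangent bundle of $X/\cyc\gamma$. A
{\sl minimal set} will mean a minimal non-empty compact invariant subset of
$\Lambda$. The lines in minimal sets are called {\sl recurrent}.

\begin{lemma}\label{calib}
A recurrent line is calibrated by every $\gamma$-function.
\end{lemma}

{\sl Proof.} Along any line $\alpha$ from $\gamma^-$ to $\gamma^+$ the function
$t-u(\alpha(t))$ is non-decreasing, and it is bounded by (\ref{stable}). So the
continuous function $F(\dot\alpha(0))=1-u(\alpha(1))+u(\alpha(0))\geq0$ has a
finite integral along each orbit of $\Lambda$. In a minimal set, orbits return to
every open subset with bounded gaps. Hence $F$ vanishes there.
\qed

In particular, if $x$ lies on a recurrent line, then following this line up to a
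close return gives curves from $x$ to $\gamma^kx$ of length $k\ell+o(1)$, for a
sequence $k\to\infty$. We call them {\sl returns}.

Among the non-empty compact invariant subsets of $\Lambda$, choose one whose
projection $K\subset M$ maximizes $\int_M\mathrm{dist}(\cdot,K)$. It exists by
compactness for the Hausdorff distance. Any such subset that projects into $K$
then projects onto $K$. Put $\tilde K=\pi^{-1}(K)$ and
$$\W=\{W\in C^\infty(M):\ W=0\hbox{ on }K,\ W>0\hbox{ off }K\}\,,\qquad
g_W=(1+W)^2g\,.$$
The set $\W$ contains arbitrarily small functions.

\begin{lemma}\label{adapted}
Let $W\in\W$. The number $\ell$ is the same for $g_W$ as for $g$. The minimal
sets of $g_W$ are the minimal sets of $g$ that project onto $K$, and there are
finitely many of them. If a line of $g_W$ ends at $\gamma^+$, lies in $\tilde K$
and is calibrated by a $\gamma$-function of $g_W$, then it is recurrent.
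\end{lemma}

{\sl Proof.} Lengths increase, and they are unchanged in $\tilde K$. So the
returns show that $\ell$ is unchanged, and the lines of $g$ in $\tilde K$ are
lines of $g_W$. A $\gamma$-function of $g$ is one for $g_W$, and by Lemma
\ref{calib} it calibrates the recurrent lines of $g_W$. These lines therefore lie
in $\tilde K$ and are lines of $g$. This identifies the minimal sets.

Let $\Ma$ be one of them, and let $|\Ma|\subset X$ be the union of its lines. The
closed sets $h|\Ma|$, $h\in\Gamma$, cover $\tilde K$. By Baire's theorem there is
an open ball $U$ with $\emptyset\neq U\cap\tilde K\subset|\Ma|$. By minimality,
$\Ma$ has a neighbourhood $\mathcal U$ such that every geodesic with a velocity
in $\mathcal U$ enters $\cyc\gamma U$. Consider a line in $\tilde K$ which is
calibrated by a $\gamma$-function and has a velocity in $\mathcal U$. It meets a
line of $\Ma$, which is calibrated by the same function, so the two coincide.

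If a line ends at $\gamma^+$, its $\omega$-limit set contains a minimal set, and
the last assertion follows. An infinite sequence of distinct minimal sets would
accumulate on an invariant set containing some $\Ma$. It would then enter
$\mathcal U$, which we have just excluded.
\qed

Let $\Ma_1,\dots,\Ma_q$ be these minimal sets, and choose $x_i\in|\Ma_i|$. For a
turn $\beta$, a {\sl $\beta$-arc of type $(i,j)$} is a curve $\sigma$ from
$\gamma^{-a}x_i$ to $\beta\gamma^bx_j$. The integers $a,b$ are its {\sl exponents}.
Its reduced length, and the cost of the triple $(\beta,i,j)$, are
$$R_W(\sigma)=\mathrm{length}_{g_W}(\sigma)-(a+b)\ell\,,\qquad
T^W(\beta,i,j)=\inf_\sigma R_W(\sigma)\,.$$
The difference $R_W(\sigma)-T^W(\beta,i,j)$ is the {\sl excess} of $\sigma$. By
adding returns we can make the exponents as large as we like, at an arbitrarily
small price. Since $\gamma^-\neq\beta\gamma^+$, for $a,b\geq0$ the distance
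between the ends is $(a+b)\ell+O(1)$, both for $g$ and for $g_W$. Thus $T^W$ is
finite, and
\begin{equation}\label{mass}
\int_\sigma W\,ds\leq R_W(\sigma)+C\qquad(a,b\geq0)\,,
\end{equation}
where $ds$ refers to $g$, and $C$ depends on $\beta$ but not on $W$.

An {\sl optimal sequence} is a sequence of arcs of a given triple whose exponents
tend to $+\infty$ and whose excess tends to $0$. It is almost minimizing, and it
passes at bounded distance from $o$. Its subsequential limits are lines from
$\gamma^-$ to $\beta\gamma^+$, which we call the {\sl transitions} of the triple.

\begin{lemma}\label{limits}
No transition is contained in $\tilde K$. Let $\sigma_n$ be an optimal sequence,
and suppose that translates $h_n\sigma_n$ converge to a curve not contained in
$\tilde K$. Then this curve is a line. Either its ends are $h\gamma^-,h\gamma^+$
for some $h$, or $h_n$ is constant along a subsequence.
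\end{lemma}

{\sl Proof.} Let $y\in\sigma_n$. The part of $\sigma_n$ before $y$ has length at
most $a\ell+u_{x_i}(y)+o(1)$, since otherwise we could improve $\sigma_n$ by
starting from another point $\gamma^kx_i$. So the limits of the curves
$\gamma^{k_n}\sigma_n$ are calibrated by $u_{x_i}$. In the same way the limits of
$\gamma^{k_n}\beta^{-1}\sigma_n$ are calibrated by $v_{x_j}$. If $\tau$ is a
transition, then $\beta^{-1}\tau$ ends at $\gamma^+$ and does not start at
$\gamma^-$. By Lemma \ref{adapted} it is not contained in $\tilde K$.

Now take $y_n\in\sigma_n$ with $h_ny_n$ bounded, and pass to subsequences. If
$y_n$ is bounded, $h_n$ is constant. Otherwise $y_n$ is at bounded distance from
$\gamma^{-k_n}o$ or from $\beta\gamma^{k_n}o$, with $k_n\to\infty$. In the first
case $h_n\gamma^{-k_n}$ is constant. The limit of $\gamma^{k_n}\sigma_n$ is a
line from $\gamma^-$ to $\gamma^+$, or else a calibrated ray issuing from a point
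$\gamma^kx_i$. Such a ray is part of the recurrent line through that point, so it
lies in $\tilde K$ and is excluded. The second case is symmetric.
\qed

\begin{lemma}\label{cut}
Let $W_n\to W$ uniformly in $\W$ and $m_n\to\infty$. Let $\alpha_n$ be almost
minimizing for the metrics $g_{W_n}$, going from a bounded distance of $o$ to a
bounded distance of $\gamma^{m_n}o$. Then $\alpha_n$ passes within $o(1)$ of a
point $\gamma^kx_i$ with $m_n/3\leq k\leq2m_n/3$.
\end{lemma}

{\sl Proof.} The curves $\gamma^{-[m_n/2]}\alpha_n$ subconverge to a line from
$\gamma^-$ to $\gamma^+$. Its orbit closure contains some $\Ma_i$, so it comes
arbitrarily close to $\cyc\gamma x_i$.
\qed

To {\sl cut} $\alpha_n$ at this point will mean to insert a round trip of length
$o(1)$ to it, and to divide the curve there.

The next three propositions are proved in sections \ref{chains} and
\ref{reduction}. The first one isolates finitely many transitions.

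\begin{proposition}\label{select}
Let $W\in\W$ and let $t_0,\dots,t_k$ be triples. There is $W'\in\W$, with
$W'\geq W$ and arbitrarily {\rm C}$^\infty$-close to $W$, such that
$T^{W'}(t_l)=T^W(t_l)$ for all $l$. There are also transitions $\tau_l$ of $t_l$
for $W'$, and a ball $B$ centred on $\tau_0$ whose closure is disjoint from
$\tilde K$ and from its own translates. For every triple $t$ with
$T^{W'}(t)=T^W(t)$ they satisfy:

a) every transition of $t$ for $W'$ has the form $h\tau_l$;

b) if $\sigma_n$ is an optimal sequence of $t$ for $W'$ and $h_n\sigma_n$ meets
$B$ for all $n$, then along a subsequence $h_n$ is constant and
$h_n\sigma_n\to\tau_0$.
\end{proposition}

The second one describes the lines that follow a periodic chain of turns. Let
$W\in\W$, and let $(\beta_s,i_s)_{s\in\Z}$ be a sequence of turns and indices of
period $p$. Suppose we are given numbers $w_s(i)$, with $w_{s+p}(i)-w_s(i)$
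independent of $s$ and $i$, such that
$$T^W(\beta_s,i,j)\geq w_{s+1}(j)-w_s(i)\,.$$
Call $(s,i,j)$ {\sl tight} if equality holds. Assume that all the
$(s,i_s,i_{s+1})$ are tight, and that all the tight $(0,i,j)$ have one and the
same transition. Choose optimal sequences for the triples
$(\beta_s,i_s,i_{s+1})$, periodically in $s$. With $a_s,b_s$ the exponents of
their $n$-th terms, put
\begin{equation}\label{word}
m_s=b_s+a_{s+1}\,,\qquad h_0=1\,,\qquad h_{s+1}=h_s\beta_s\gamma^{m_s}\,,\qquad
\zeta_n=h_p\,.
\end{equation}
The translates by $h_s$ of the chosen arcs fit together into a
$\zeta_n$-invariant curve, which we call the {\sl model curve}. Since
$\gamma^-\neq\beta_s\gamma^+$, for large $n$ the points $h_so$ form a
quasi-geodesic with uniform constants. Its ends are $\zeta_n^\pm$.

\begin{proposition}\label{chain}
Let $W_n\in\W$ satisfy $|W_n-W|\leq o(1)\,W$, and let $\alpha_n$ be any line of
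$g_{W_n}$ from $\zeta_n^-$ to $\zeta_n^+$. For large $n$ one can cut $\alpha_n$
into curves $h_s\sigma_s$, where $\sigma_s$ is a $\beta_s$-arc of tight type. As
$n\to\infty$, the exponents of $\sigma_s$ tend to $+\infty$ and its excess for
$W$ tends to $0$, uniformly in $s$.
\end{proposition}

\begin{proposition}\label{single}
After an arbitrarily {\rm C}$^\infty$-small conformal change of $g$, there is a
simple element $\gamma$ for which $q=1$.
\end{proposition}


\section{Proof of Theorem 1.}

Openness is easy. Suppose that $c$ is the only line from $\zeta^-$ to $\zeta^+$,
and that it is hyperbolic. For C$^2$-close metrics, all the lines with these ends
are uniformly C$^1$-close to $c$. Otherwise, translating by powers of $\zeta$ and
passing to a limit, we would find a second line. But the only orbit that stays
near a hyperbolic closed orbit, after a C$^1$-small change of the flow, is its
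continuation.

For the density we may assume $q=1$ by Proposition \ref{single}, and we drop the
indices $i,j$ from the triples. We may replace $O$ by a translate, at the cost of
conjugating $\zeta$. Since $\Gamma$-orbits are dense in the perfect set
$\partial X$, we can then find a turn $\beta$ with
$(\gamma^-,\beta\gamma^+)\in O$. Let $\beta'$ be a turn in another double coset.

By Proposition \ref{select} and rule (\ref{ends}), there are an arbitrarily small
$W\in\W$ and a ball $B$ with the following properties. The turn $\beta$ has a
single transition $\tau$, which passes through the centre of $B$. The terms of an
optimal sequence for $\beta$ eventually miss all the translates of $B$ except $B$
itself. Those of an optimal sequence for $\beta'$ eventually miss all of them.

\medskip\noindent{\bf A box around $\tau$.}
Take Fermi coordinates $(t,y)\in\R\times\R^\nu$ for $g_W$ along $\tau$, and a
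small box $Q=\{|t|\leq4r,\ |y|\leq r\}$ in $B$. Consider metrics C$^2$-close to
$g_W$, and geodesics that cross $Q$ within a small distance $\rho$ of $\tau$.
These geodesics are graphs $y(t)$. The difference $\Delta$ of two of them, for the
same metric, satisfies $|\ddot\Delta|\leq C(|\Delta|+|\dot\Delta|)$. So it is
within $CrD$ of an affine function, where $D=\sup|\Delta|$. If $r$ is small, there
is therefore $c_0>0$ such that
\begin{equation}\label{affine}
\int_E|\Delta|^2dt\geq2c_0D^2\qquad
\hbox{for every }E\subset[-r,r]\hbox{ of measure at least }r.
\end{equation}

Let $\varphi\geq0$ be an even bump function supported in $(-1,1)$ and equal to
$1$ near $0$. Put $\psi=\varphi(t/r)\varphi(|y|/r)\,(y,ty)$, with values in
$\R^{2\nu}$, and extend it by $\Gamma$-invariance and by zero. For
$\theta\in\R^{2\nu}$ and a curve $\sigma$ set
$$g_\theta=(1+\theta\cdot\psi)^2g_W\,,\qquad m(\sigma)=\int_\sigma\psi\,ds_W\,.$$
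On the space of geodesic graphs, the derivative of $m$ at $\tau$ sends a normal
Jacobi field $J$ to $\int\varphi(t/r)(J,tJ)\,dt$. This map is invertible for small
$r$, because $J$ is nearly affine. We fix $r$, and then $\rho$, so that for small
$\theta$ any two of our geodesics of $g_\theta$ satisfy
\begin{equation}\label{moments}
D\leq C\,|m(y)-m(y')|\,.
\end{equation}

Finally, let $\Phi(y,y')$ be the $g_W$-distance from $(2r,y)$ to $(3r,y')$. For
small $y,y'$ it is smooth, and we let $C_1$ bound its mixed second derivative.
All our further perturbations vanish on the part of $B$ outside $Q\cap\{|t|<r\}$,
so they do not change $\Phi$.

\medskip\noindent{\bf Infinitely many turns through the box.}
Choose optimal sequences for $\beta$ and $\beta'$. Let $k_n$ be the sum of the
last exponent of the first and the first exponent of the second. We may assume
that $k_n$ is strictly increasing. Put $\mu_n=\beta\gamma^{k_n}\beta'$. The points
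$\mu_n\gamma^+$ are distinct and tend to $\beta\gamma^+$. So for large $n$ the
element $\mu_n$ is a turn and $(\gamma^-,\mu_n\gamma^+)\in O$. We claim that there
are $\eta>0$, $n_0$ and $C_2$ with the following property.

\medskip
$(*)$ {\sl Let $n\geq n_0$ and $|W'-W|\leq\eta W$. Every $\mu_n$-arc with
exponents at least $1/\eta$, and with excess at most $\eta$ for $W'$, misses $hB$
for all $h\neq1$. It crosses $Q$, and its part between its first and last points
in $Q$ stays within $\rho$ of $\tau$ and has $g_{W'}$-length at most $C_2$.}
\medskip

Otherwise there are counterexamples $\sigma_n$, $W_n$ with $\eta\to0$, along a
subsequence $n\to\infty$. Joining the two optimal sequences and using
(\ref{mass}), we get
$$T^{W_n}(\mu_n)\leq T^W(\beta)+T^W(\beta')+k_n\ell+o(1)\,.$$
By Lemma \ref{cut} we can cut $\sigma_n$ into a $\beta$-arc and a translate of a
$\beta'$-arc, with exponents tending to $+\infty$. Their reduced lengths for
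$W_n$ add up to at most $T^W(\beta)+T^W(\beta')+o(1)$. By (\ref{mass}) the same
holds for $W$. So both are optimal sequences for $W$, and this contradicts the
choice of $\tau$ and $B$.

\medskip\noindent{\bf Uniform convexity.}
Fix $\epsilon>0$ so small that, for $\theta\in[-2\epsilon,2\epsilon]^{2\nu}$, the
metric $g_\theta$ is as close to $g_W$ as we wish and all of the above applies to
it. For $n\geq n_0$ let $T_n(\theta)$ be the cost of $\mu_n$ for $g_\theta$. It is
an infimum of affine functions with slopes $m(\sigma)$, so it is concave. By
$(*)$ it is Lipschitz, with a constant independent of $n$.

Call $n$ {\sl good} at $\theta\in[-\epsilon,\epsilon]^{2\nu}$ if, for each
coordinate $j$, the partial derivative exists and
$$T_n(\theta+ue_j)\geq T_n(\theta)+u\,\partial_jT_n(\theta)-Au^2
\qquad\hbox{for }|u|\leq\epsilon\,.$$
On each segment parallel to $e_j$, the second derivative of $T_n$ is a measure of
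bounded mass. By the Hardy-Littlewood maximal inequality we can choose $A$,
independent of $n$, so that each $n$ is good on at least half of the cube.
Consequently, for every $N$ there is a $\theta$ at which at least $N$ indices are
good.

Let $n$ be good at $\theta$. Let $\sigma$ be a $\mu_n$-arc with exponents at least
$1/\eta$ and excess $e\leq\min(\eta,A\epsilon^2)$ for $g_\theta$. We have
$T_n(\theta+ue_j)\leq T_n(\theta)+e+u\,m_j(\sigma)$. Taking $u=\pm\sqrt{e/A}$ gives
$$|m_j(\sigma)-\partial_jT_n(\theta)|\leq2\sqrt{Ae}\,.$$
Now replace the part of $\sigma$ that crosses $Q$ by the minimizing segment with
the same ends. The new arc $\hat\sigma$ has excess between $0$ and $e$. So it
satisfies the same estimate, and the replaced part is within $C\sqrt e$ of the
segment. By (\ref{moments}), the turn $\mu_n$ has a single transition, given in
$Q$ by a graph $y_*(t)$, and the segment is within $C\sqrt e$ of it. Therefore
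\begin{equation}\label{growth}
|y-y_*(t)|\leq C_3\sqrt e\qquad\hbox{at all points }(t,y)\hbox{ of }\sigma
\hbox{ in }Q\,.
\end{equation}
The essential point is that $C_3$ depends neither on $n$ nor on $\theta$.

We now put $\kappa=1/(2C_2C_3^2)$ and choose $N\geq2$ with
\begin{equation}\label{N}
N\kappa c_0>4C_1\,.
\end{equation}
Choose $\theta$ with $N$ good indices, and write $g_*=g_\theta$. Denote the
corresponding turns by $\beta_0,\dots,\beta_{N-1}$, and their transitions by
$\tau_i$, with graphs $y_i(t)$. We extend these lists periodically.

\medskip\noindent{\bf The closed geodesic.}
The lines $\tau_i$ have different pairs of ends, so any two meet at most once.
Choose a compact set $E\subset(-r,r)$, of measure at least $r$, on which the
$y_i(t)$ are pairwise distinct. Let $\chi_i$ be a smooth function with values in
$[0,1]$, equal to $1$ near the graph of $y_i$ over $E$, and supported within
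$\delta$ of it. Define the $\Gamma$-invariant auxiliary metric
$$g^-=\Big(1-\kappa\sum_i\chi_i\,|y-y_i(t)|^2\Big)^2g_*\,.$$
For small $\delta$ it has the form $g_{W^-}$ with $W^-\in\W$. It need not be close
to $g_*$ in the C$^\infty$ topology.

We claim that, for small $\delta$, the optimal sequences of $\beta_i$ are the same
for $g^-$ and for $g_*$. Take one for $g^-$, and let $e$ be the excess for $g_*$
of one of its terms $\sigma$. Since $g^-\leq g_*$,
$$e\leq o(1)+\kappa\int_\sigma\sum_j\chi_j\,|y-y_j(t)|^2\,ds_*\,.$$
By (\ref{mass}) the integral is $O(\delta^2)$. So $(*)$ and (\ref{growth}) apply,
and in $Q$ the arc $\sigma$ is within $O(\delta)$ of $\tau_i$. It therefore misses
the support of $\chi_j$ for $j\neq i$. Using (\ref{growth}) again,
$e\leq o(1)+\kappa C_2C_3^2\,e=o(1)+e/2$. Thus $e\to0$ and the integral tends to
$0$. The two costs are then equal, and the claim follows. We fix $\delta$.

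Form the elements $h_s$ and $\zeta_n$ of (\ref{word}) from optimal sequences of
the $\beta_s$, with period $N$. Since $q=1$, the $w_s$ are just the partial sums
of the costs. Let
$$L_n=\min_{x\in X}d^-(x,\zeta_nx)\,,$$
where $d^-$ is the distance of $g^-$. Let $c_n$ be a $\zeta_n$-invariant geodesic
of $g^-$ of period $L_n$. Its subarcs of length $L_n$ are minimizing, so it is a
uniform quasi-geodesic and passes at bounded distance from the points $h_so$. By
Lemma \ref{cut} we can cut it, periodically, into translates by $h_s$ of
$\beta_s$-arcs with exponents tending to $+\infty$. One period of $c_n$ is no
longer than one period of the model curve. So these arcs form optimal sequences.

Hence, for large $n$, the only translates of $B$ that $c_n$ meets are the $h_sB$.
In $h_sQ$ it is a graph $y_s^n(t)$, which depends only on $s$ modulo $N$ and tends
to $y_s$. The convergence is C$^\infty$, because these are geodesics of the fixed
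metric $g^-$. Also
$(\zeta_n^-,\zeta_n^+)\to(\gamma^-,\beta_0\gamma^+)\in O$.

Take any sequence $\kappa_n\geq\kappa$ tending to $\kappa$, and recentre the wells:
$$g_n=\Big(1-\kappa\sum_i\chi_i\,|y-y_i(t)|^2
+\kappa_n\sum_i\chi_i\,|y-y_i^n(t)|^2\Big)^2g_*\,.$$
Then $g_n\to g_*$ in the C$^\infty$ topology. We have $g_n\geq g^-$, with equality
along $c_n$. So $c_n$ is a geodesic of $g_n$ of period $L_n$.

\medskip\noindent{\bf It is the only line.}
Let $\alpha$ be any line of $g_n$ from $\zeta_n^-$ to $\zeta_n^+$. Apply
Proposition \ref{chain} to $g_*$. For large $n$, the line $\alpha$ crosses each
$h_sQ$ as a graph $z_s(t)$ which is uniformly close to $y_s$. Put
$D_s=\sup|z_s-y_s^n|$. By (\ref{affine}), the $g_n$-length of this crossing
exceeds its $g^-$-length by at least $\kappa c_0D_s^2$.

Let $P_s$ be the point $h_s(3r,z_s(3r))$ of $\alpha$, and let $A_s$ be the
$g_n$-length of $\alpha$ from $P_s$ to $P_{s+N}$. Follow $\alpha$ from $P_s$ until
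the section $t=2r$ of $h_{s+N}Q$. Then go by a minimizing segment to $\zeta_nP_s$
instead of $P_{s+N}$. This curve has $g^-$-length at least $L_n$. Hence
$$A_s-L_n\geq\kappa c_0\sum_{k=s+1}^{s+N}D_k^2
+\Phi\big(z_{s+N}(2r),z_{s+N}(3r)\big)-\Phi\big(z_{s+N}(2r),z_s(3r)\big)\,.$$
Replacing the first argument of both terms $\Phi$ by $y_s^n(2r)$ changes their
difference by at most $C_1D_{s+N}(D_{s+N}+D_s)$. Put
$$F_s=\Phi\big(y_s^n(2r),z_s(3r)\big)-\Phi\big(y_s^n(2r),y_s^n(3r)\big)\,,$$
so that $|F_s|\leq CD_s$. We obtain
$$A_s-L_n\geq F_{s+N}-F_s+\kappa c_0\sum_{k=s+1}^{s+N}D_k^2
-2C_1(D_s^2+D_{s+N}^2)\,.$$

Sum this over $-J\leq s<J$, where $J$ is a multiple of $N$. Let $b_J$ be the sum
of the $D_s$ over $[-J,-J+N)\cup[J,J+N)$. In each residue class modulo $N$, the
$A_s$ add up to the length of a minimizing segment of $\alpha$, which we compare
with the corresponding segment of $c_n$. So the left sides add up to at most
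$Cb_J$. The terms $F_s$ telescope. Therefore
$$(N\kappa c_0-4C_1)\sum_{k=-J+N}^{J-1}D_k^2\leq C'b_J\,,$$
with $C'$ independent of $J$. The factor on the left is positive by (\ref{N}), and
$b_J$ is bounded. So $\sum D_k^2<\infty$. Then $b_J\to0$, and the inequality
forces $D_k=0$ for all $k$. Thus $\alpha=c_n$. As there is at least one line from
$\zeta_n^-$ to $\zeta_n^+$, the geodesic $c_n$ is a line, and it is the only one.

\medskip\noindent{\bf It is hyperbolic.}
We apply the above twice, with $\kappa_n=\kappa$ and with $\kappa_n>\kappa$. For
the first metric $c_n$ is a line, so its index form is non-negative. The index
form of the second metric is therefore at least a positive multiple of
$\int\sum_i\chi_i|J|^2$, for compactly supported normal fields $J$.

Suppose that the Poincar\'e map of the second metric had an eigenvalue of modulus
one. There would be a non-zero complex normal Jacobi field $J$ with $|J|$ and
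$|J'|$ periodic. Cut it off outside $k$ periods. Its index form stays bounded as
$k\to\infty$, while the integral above grows linearly. This contradiction proves
the theorem.
\qed


\section{Transitions and chains}\label{chains}

{\bf Proof of proposition \ref{select}.}
Choose optimal sequences $\sigma_n^l$ of $t_l$ for $W$. After extracting, they
converge to transitions $\tau_l$, and the compact sets
$K\cup\bigcup_l\pi(\sigma_n^l)$ converge in the Hausdorff distance to a set $S$.
Put $\tilde S=\pi^{-1}(S)$. Let $f\geq0$ be a small smooth function whose zero set
is $S$, and let $W'=W(1+f)$. The supremum of $f$ on $\sigma_n^l$ tends to $0$, so
$\int_{\sigma_n^l}(W'-W)\,ds\to0$ by (\ref{mass}). Thus the costs of the $t_l$ are
unchanged, and the $\sigma_n^l$ are optimal for $W'$.

Take a point outside $\tilde K$, and a small ball around it whose double has its
closure disjoint from $\tilde K$ and from its own translates. Each $h$ for which
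$h\sigma_n^l$ meets the ball contributes a fixed positive amount to
$\int_{\sigma_n^l}W\,ds$. So there are boundedly many such $h$. Extracting again
and using Lemma \ref{limits}, we see that in this ball $\tilde S$ is covered by
finitely many lines of $g_{W'}$. Each of them is a translate of some $\tau_l$, or
has ends $h\gamma^-,h\gamma^+$.

The line $\tau_0$ leaves $\tilde K$, and it meets any other line at most once. So
we can choose a small ball $B$ centred on $\tau_0$, away from $\tilde K$, whose
double meets $\tilde S$ only in $\tau_0$.

Now let $T^{W'}(t)=T^W(t)$, and let $\sigma_n$ be an optimal sequence of $t$ for
$W'$. Since $R_W(\sigma_n)\geq T^W(t)$, we have $\int_{\sigma_n}(W'-W)\,ds\to0$.
Hence every limit of translates of $\sigma_n$ lies in $\tilde S$. A transition of
$t$ leaves $\tilde K$, so it shares two points with one of the lines found above,
and it has the same image. By (\ref{ends}) it is some $h\tau_l$, with the same
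orientation. This proves a).

In b), a limit of $h_n\sigma_n$ contains an arc of $\tau_0$. By Lemma
\ref{limits} it is a line, so it has the same image as $\tau_0$. Rule
(\ref{ends}) excludes the ends $h\gamma^\pm$, and it also excludes the opposite
orientation. So $h_n$ is constant along a subsequence, and the limit is $\tau_0$.
\qed

{\bf Proof of proposition \ref{chain}.}
The line $\alpha_n$ passes at bounded distance from the points $h_so$, in their
order. By Lemma \ref{cut} we can cut it at points $h_s\gamma^{-a}x_i$ with
$m_{s-1}/3\leq a\leq2m_{s-1}/3$. The round trips have length $o(1)$ uniformly in
$s$, as one sees by applying the lemma to the worst $s$ for each $n$. We obtain
$\beta_s$-arcs $\sigma_s$ whose exponents tend to $+\infty$.

For a $\beta_s$-arc $\sigma$ of type $(i,j)$, call
$R_W(\sigma)-w_{s+1}(j)+w_s(i)\geq0$ its {\sl slack}. Let $e_s$ be the slack of
$\sigma_s$. There are finitely many types, so it suffices to show that
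$\sup_se_s\to0$.

For $s<s'$ we compare $\alpha_n$, from the start of its piece $s$ to the end of
its piece $s'$, with the following curve. It joins the model curve by a
$\beta_s$-arc, follows it, and comes back by a $\beta_{s'}$-arc. Let $e'$ and
$e''$ be the slacks of these two connecting arcs, which we take bounded. The
multiples of $\ell$ and the numbers $w$ add up to the same total on both curves.
By (\ref{mass}), passing from $W_n$ to $W$ changes the length of each piece by
$o(1)$. Since $\alpha_n$ is minimizing, we get
\begin{equation}\label{compare}
\sum_{k=s}^{s'}e_k\leq e'+e''+\epsilon_n(s'-s+1)\,,
\end{equation}
where $\epsilon_n\to0$ also bounds the slacks of the model curve.

Let $z$ be a point of the common transition of the tight $(0,i,j)$. Given
$\rho>0$, there is $\eta\in(0,\rho)$ such that, for large $n$, our $\beta_0$-arcs
of slack at most $\eta$ pass within $\rho$ of $z$. Call $s\in p\Z$ {\sl good} if
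$e_s\leq\eta$, and {\sl bad} otherwise. At a good index we can exchange the halves
of $\sigma_s$ and of the model arc near $z$. The slacks of the two new arcs are
non-negative and their sum is at most $C\rho$. So if $s$ and $s'$ are good, we may
take $e',e''\leq C\rho$ in (\ref{compare}).

Take $n$ so large that $p\,\epsilon_n<\eta$, and fix any $k\in\Z$. By
(\ref{compare}) with bounded $e',e''$, there are good indices on both sides of
$k$. Let $s<k<s'$ be the nearest ones. Let $J$ be the number of multiples of $p$
strictly between them, other than $k$. These are all bad, and
$s'-s\leq(J+2)p$. Hence
$$e_k+J\eta\leq2C\rho+\epsilon_n\big((J+2)p+1\big)\,,$$
and so $e_k\leq2C\rho+(2p+1)\epsilon_n$. Since $\rho$ is arbitrary, this ends the
proof.
\qed


\section{Reduction to a single minimal set}\label{reduction}

The minimal sets $\Ma_i$ all have the same projection, so a conformal factor may
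be unable to tell them apart. We shall replace $\gamma$ by an element whose lines
are easier to distinguish.

We regard the costs of a turn as weights on the complete directed graph with
vertices $1,\dots,q$, loops included. Recall an elementary fact. If no closed walk
in a finite weighted graph has negative weight, there is a function $w$ on the
vertices such that each edge $(i,j)$ has weight at least $w(j)-w(i)$. One can take
for $w(j)$ the least weight of a walk ending at $j$. Equality holds along closed
walks of weight zero.

\medskip
{\bf Proof of proposition \ref{single}.}
Start with any simple $\gamma$, a small $W_0\in\W$, and two turns $\beta,\beta'$
in different double cosets.

Let $\lambda$ be the least mean weight of a cycle for $T^{W_0}(\beta,\cdot,\cdot)$.
Apply Proposition \ref{select} to the edges $(i_l,j_l)$ of one cycle of mean
$\lambda$. We get $W_1$, and transitions $\tau_l$. Write
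$T=T^{W_1}(\beta,\cdot,\cdot)$. Its least mean is still $\lambda$, and we call the
cycles of mean $\lambda$ for $T$ {\sl critical}.

The union $G$ of the critical cycles is strongly connected. Indeed, an edge
$(i,j)$ of a critical cycle has the same cost for $W_0$ and $W_1$. By Proposition
\ref{select} a) and (\ref{ends}), some $\tau_l$ is a transition of $(\beta,i,j)$.
Exchanging two optimal sequences at a point of $\tau_l$ gives
$$T(i,j_l)+T(i_l,j)\leq T(i,j)+T(i_l,j_l)\,.$$
So this cycle and the chosen one merge into a closed walk of mean $\lambda$, which
is a union of critical cycles.

Subtract $\lambda+w(j)-w(i)$ from $T(i,j)$, with $w$ chosen so that all the
$\beta$-edges have non-negative weight and those of $G$ have weight zero. Subtract
$w(j)-w(i)$ from the weight $T^{W_1}(\beta',i,j)$ of each $\beta'$-edge. Let $c$ be
the least weight of a walk that starts and ends in $G$ and contains exactly one
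$\beta'$-edge. Such a walk can be closed up by an arbitrarily long walk in $G$. So
for some arbitrarily large $p$ there is a closed walk of weight $c$ consisting of
one $\beta'$-edge followed by $p-1$ $\beta$-edges.

If $p$ is large, any closed walk made of $k\leq q$ such blocks has weight at least
$kc$. If each string of $\beta$-edges visits $G$, this follows by dividing the walk
there. If one string avoids $G$, it contains at least $(p-1)/q-1$ cycles of
positive weight, and the total exceeds $q|c|$. A closed walk with more than $q$
blocks splits into shorter ones, so the bound holds for all $k$.

Put $\beta_s=\beta'$ for $s\in p\Z$ and $\beta_s=\beta$ otherwise. Apply the
elementary fact to the graph with vertices $(s,i)$, $s\in\Z/p\Z$, after
subtracting $c/p$ from each weight. Undoing the normalizations, we get numbers
$w_s(i)$ and a $p$-periodic sequence $i_s$ such that
$T^{W_1}(\beta_s,i,j)\geq w_{s+1}(j)-w_s(i)$, with equality along $(i_s)$.

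Apply Proposition \ref{select} again, to the $p$ triples $(\beta_s,i_s,i_{s+1})$,
$0\leq s<p$. We get $W_2$, a transition $\tau_0$ and a ball $B$. The inequalities
persist for $W_2$, with equality along $(i_s)$. A triple which is tight for $W_2$
has the same cost for $W_1$ and $W_2$. Only one of the selected triples has its
turn in the double coset of $\beta'$. So by a) and (\ref{ends}), $\tau_0$ is the
only transition of the tight $(0,i,j)$.

We can now apply Proposition \ref{chain} with $W_n=W_2$, and combine it with
Proposition \ref{select} b) and (\ref{ends}). For large $n$, the element
$\zeta=\zeta_n$ has the following property for the metric $g_{W_2}$:
\begin{center}
{\sl every line from $\zeta^-$ to $\zeta^+$ meets $hB$ if and only if
$h\in\cyc\zeta$.}
\end{center}
An element that preserves $\{\zeta^-,\zeta^+\}$ permutes the images of these
lines, so it lies in $\cyc\zeta$. Thus $\zeta$ is simple.

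Let $\Ma$ and $\Ma'$ be minimal sets of $\zeta$, for $g_{W_2}$, with the same
projection to $M$. A line of $\Ma'$ contains a point of $B$, and this point lies on
$h\alpha$ for some $h\in\Gamma$ and some line $\alpha$ of $\Ma$. Then $\alpha$
meets $h^{-1}B$, so $h\in\cyc\zeta$. A line of $\Ma$ therefore meets a line of
$\Ma'$, and by Lemma \ref{calib} they coincide. Hence $\Ma=\Ma'$. By Lemma
\ref{adapted}, $q=1$ for the metric $g_{W_2}$ and the element $\zeta$.
\qed


\section{Global solutions}

{\bf Proof of corollary \ref{cor}.}
For a), apply Theorem \ref{main} to a countable basis of open sets $O$. This gives
a dense set of pairs, each joined by a single line which covers a hyperbolic
closed geodesic. Fix $k\geq1$, and consider the pairs such that, for any two lines
joining them, each point of the first in $\bar B(o,k)$ is at distance less than
$1/k$ from the second. This set is open, because limits of lines are lines. The
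intersection over all $k$ is the set of pairs joined by a single line. So this set
is a dense $G_\delta$.

For b), suppose that a single line joins $\zeta^-$ to $\zeta^+$, and let $z$ be a
point on it. Given $\epsilon>0$, by compactness there are neighbourhoods $U^\pm$ of
$\zeta^\pm$ in $X\cup\partial X$ such that every minimizing segment from $U^-$ to
$U^+$ passes within $\epsilon$ of $z$. Thus
$$0\leq d(x,z)+d(z,y)-d(x,y)\leq2\epsilon\qquad
\hbox{for }x\in U^-\cap X,\ y\in U^+\cap X\,.$$
Let $\xi$ be a Myrberg point and $y,y'\in X$. There is $h\in\Gamma$ such that
$h\xi$ is in the interior of $U^-$ and $hy,hy'\in U^+$. So the oscillation of
$d(x,y')-d(x,y)$, for $x$ near $\xi$, is at most $4\epsilon$. Consequently
$$u_\xi(y)=\lim_{x\to\xi}\,\big(d(x,y)-d(x,o)\big)$$
exists. The limits of minimizing segments from $x$ to $y$ are calibrated by
$u_\xi$, so it is a solution coming from $\xi$.

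Let $u$ be another one, and let $x$ lie on a calibrated ray from $\xi$ to $y$.
Then $u(y)=u(x)+d(x,y)$ and $u(y')\leq u(x)+d(x,y')$. Letting $x\to\xi$ gives
$u(y')-u(y)\leq u_\xi(y')-u_\xi(y)$. Exchanging $y$ and $y'$, we conclude that
$u-u_\xi$ is constant.
\qed


\section{Examples.}\label{examples}

Neither the theorem nor the corollary holds for all metrics. In both of the
following examples the obstruction is a symmetry.

Let $\Gamma$ be a torsion-free cocompact lattice of $SL(2,\R)$ which embeds in
$SU(2)=\S^3$. Arithmetic lattices coming from a quaternion algebra over a real
quadratic field, ramified at one infinite place, have such an embedding by Galois
conjugation. Let $\Gamma$ act on the Riemannian product
$X=\mathbf H^2\times\S^3$, by left multiplication on the second factor. The
quotient is a closed manifold of dimension five. The lines of $X$ are the products
of a geodesic of $\mathbf H^2$ with a point of $\S^3$. No non-trivial element of
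$\Gamma$ fixes a point of $\S^3$, so no line covers a closed geodesic. The right
multiplications form a connected group of symmetries. As in \cite{Md}, it fixes
the Busemann functions, although it moves every line.

Now let $\Sigma$ be a closed hyperbolic surface. Give $\Sigma\times\S^2$ the
metric $f(y)^2g_\Sigma+g_{\S^2}$, where $f\geq1$ is invariant under the reflection
in the equator and equals $1$ only at the poles $y_\pm$. By the Cauchy-Schwarz
inequality, a curve $(x(t),y(t))$ in the universal covering has length at least
$$\int|\dot x|\,dt+\int\sqrt{1-f^{-2}}\,|\dot y|\,dt\,.$$
So for each geodesic $c$ of $\mathbf H^2$ the two curves $c\times\{y_\pm\}$ are
lines, and passing from one to the other costs a fixed positive amount. Let
$u_\pm$ be their Busemann functions at $c(-\infty)$, normalized to vanish at
$(c(0),y_\pm)$. Then $u_+-u_-$ is negative at $(c(0),y_+)$ and positive at
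$(c(0),y_-)$. Two solutions that do not differ by a constant thus come from every
point at infinity, and the reflection exchanges them.

We do not know whether, for a generic metric in dimension at least three, almost
every pair of points at infinity is joined by a single line. Nor have we treated
non-reversible Hamiltonians: the proof of Proposition \ref{select} uses the fact
that a line run backwards is again a line.


\end{document}
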